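\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\numberwithin{equation}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ct}{\mathbb{C}(\!(t)\!)}
\newcommand{\G}{\mathbb{G}_m}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\renewcommand{\O}{\mathcal{O}}
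\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fp}{\mathfrak{p}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\gr}{gr}

\title[Volume forms on degenerating hyperk\"ahler manifolds]{Volume forms on degenerating hyperk\"ahler manifolds: the monodromy property and Kulikov models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the non-Archimedean asymptotics of the volume form on a degenerating family of projective hyperk\"ahler manifolds, beyond the leading term. In dimension $2n$, we show that every pole of the motivic zeta function is, up to sign, a sum of $n$ exponents of periods of the symplectic form. It follows that hyperk\"ahler varieties of every dimension and deformation type have the monodromy property of Halle and Nicaise. We also extend the theorem of Kulikov, Persson and Pinkham to hyperk\"ahler manifolds: after a finite base change, every degeneration has a semistable orbifold model on which the symplectic form extends to a log symplectic form.
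\end{abstract}

\maketitle

\section{Introduction}

Let $(C,0)$ be a smooth pointed complex algebraic curve with local parameter $t$. We shrink $C$ around $0$ when convenient. Let $X\to C^*=C\setminus\{0\}$ be a smooth projective family with a nowhere vanishing relative volume form $\eta$. On an snc model with special fiber $\sum_i b_iE_i$, let $a_i$ be the order of $\eta$ along $E_i$ as a relative logarithmic form, and put $\kappa_i=a_i/b_i$.

The smallest of these numbers is well understood. Boucksom and Jonsson \cite{BJ} showed that the mass of $|\eta_t|^2$ is of order $|t|^{2\kappa_{\min}}(\log|t|^{-1})^d$, and that the rescaled measures converge to a measure on the $d$-dimensional essential skeleton of $X_{\Ct}$. Shivaprasad \cite{Shi} extended this to log-Calabi-Yau pairs, and Jonsson and Nicaise \cite{JN} proved a $p$-adic analogue.

The other $\kappa_i$ govern the lower order terms. Over a non-Archimedean field, the whole expansion is recorded by the motivic zeta function, the generating series of the motivic volumes of $X$ over the fields $\C(\!(t^{1/d})\!)$. It is given by
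\[
Z_{X,\eta}(T)=\sum_{J\neq\emptyset}(\LL-1)^{|J|-1}[\tilde E_J^\circ]\prod_{j\in J}\frac{\LL^{-a_j}T^{b_j}}{1-\LL^{-a_j}T^{b_j}}\in\mathcal M^{\hat\mu}_\C[[T]],
\]
where the $\tilde E_J^\circ$ are cyclic covers of the open strata and $\mathcal M_\C^{\hat\mu}$ is the localized equivariant Grothendieck ring \cite{HN18}. With $T=\LL^{-s}$, each $-\kappa_i$ is a candidate pole. Most candidates depend on the model, and the problem is to find the meaning of those that do not cancel. Halle and Nicaise \cite{HN18} asked whether $e^{2\pi i s}$ is a monodromy eigenvalue for each true pole $s$. If so, $X$ is said to have the \emph{monodromy property}. This is the counterpart, for Calabi-Yau degenerations, of the monodromy conjecture of Igusa and Denef--Loeser.

We answer this question for hyperk\"ahler manifolds, that is, simply connected projective manifolds whose holomorphic $2$-forms are the multiples of one symplectic form.

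\begin{mainthm}\label{ThmMonodromy}
Let $X$ be a smooth projective variety of dimension $2n$ over $\Ct$ that is geometrically hyperk\"ahler, and let $\eta$ be a volume form on $X$. Then $X$ has the monodromy property. More precisely, there is a finite set $P\subset\Z\times\Z_{>0}$ such that
\[
Z_{X,\eta}(T)\in\mathcal M_\C^{\hat\mu}\Big[T,\frac{1}{1-\LL^{a}T^{b}}\Big]_{(a,b)\in P},
\]
and $e^{2\pi i a/b}$ is an eigenvalue of the monodromy on $H^{2n}$ for every $(a,b)\in P$.
\end{mainthm}

The monodromy property was proved for abelian varieties in \cite{HN11}, and for varieties with an equivariant Kulikov model in \cite{HN18}. In both cases there is only one pole. Jaspers \cite{Jas} studied K3 surfaces with a triple-point-free model, Overkamp \cite{Ove} treated Kummer surfaces, and Pagano \cite{Pag} passed from surfaces to their Hilbert schemes of points. Theorem \ref{ThmMonodromy} makes no assumption on the dimension, the deformation type or the shape of a model.

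The poles can be located exactly, not only modulo $\Z$. Suppose that the fibers of $X\to C^*$ are hyperk\"ahler of dimension $2n$. Let $\sigma$ be a relative symplectic form and take $\eta=\sigma^n$. For a multivalued flat class $\delta\in H_2(X_t,\C)$, the period $\int_\delta\sigma_t$ is either zero or has a leading term $c\,t^\lambda(\log t)^k$ with $\lambda\in\Q$. Let $\Lambda$ be the set of these leading exponents $\lambda$. It has at most $b_2(X_t)$ elements. Let $\Lambda_k$ be the set of sums of $k$ elements of $\Lambda$, with repetitions allowed, and let $\Lambda_0=\{0\}$.

\begin{mainthm}\label{ThmModel}
The family $X\to C^*$ extends to a smooth Deligne--Mumford stack $\cY$, proper over $C$, whose special fiber has snc support and satisfies $\kappa_i\in\Lambda_n$ for every component $E_i$. In particular, the poles of $Z_{X,\eta}$ lie in $-\Lambda_n$.
\end{mainthm}

For K3 surfaces, the basic result on degenerations is the theorem of Kulikov and Persson--Pinkham \cite{Kul,PP}: after a base change there is a semistable model with trivial canonical bundle. The local analysis behind Theorem \ref{ThmModel} gives a version of it in all dimensions. Put $\lambda_0=\min\Lambda$.

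\begin{mainthm}\label{ThmKulikov}
After a base change $t=s^N$ and restriction to a small disk, $X$ extends to a complex orbifold $\tilde\cX$, proper over the disk, with the following properties.
\begin{enumerate}
\item The special fiber is reduced and snc, so $s=z_1\cdots z_r$ in suitable orbifold charts.
\item The form $t^{-\lambda_0}\sigma$ extends to an everywhere nondegenerate relative logarithmic $2$-form. In particular, the canonical bundle of $\tilde\cX$ is trivial.
\end{enumerate}
\end{mainthm}

When the monodromy is finite, smooth fillings were constructed by Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV}. For infinite monodromy, Nagai \cite{Nag} took a semistable log symplectic model as a hypothesis, and explicit models have been built for Hilbert schemes \cite{Nag,GHH}. As for K3 surfaces, the model in Theorem \ref{ThmKulikov} need not be projective. Its isotropy groups are abelian, and we do not claim that they can be removed.

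The proofs start from a minimal dlt model. We show that the logarithmic poles of $\sigma$ generate a formal torus action. This action splits the model, locally, into a toric factor and a Poisson deformation of a symplectic singularity. By Namikawa's theory, the deformation is classified by a path in a quotient $\fh/W$, and the coordinates of the path turn out to be periods of $\sigma$. Lifting the path to $\fh$ gives local simultaneous resolutions, as in the work of Brieskorn and Artin on surfaces, and we glue these to prove Theorem \ref{ThmKulikov}. The lift is not Galois invariant, so it says little about the zeta function. For Theorem \ref{ThmModel} we make no base change. We use weighted blowups that peel off the terms of the path one at a time, and each blowup replaces some of the $n$ summands of $\kappa_i$ by a larger exponent.

One recent input is essential. We use the theorem of Xu and Zhuang \cite{XZ26} that symplectic singularities are canonically conical (Theorem \ref{ThmXZ} below). It settles a conjecture of Kaledin, and extends earlier work of Namikawa and Odaka \cite{NO}. Our use of weighted blowups with canonical centers is inspired by \cite{ATW}.

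It would be interesting to treat Calabi-Yau manifolds with holonomy $SU(n)$ for $n\geq3$. Our argument does not apply to them, since it depends on the symplectic form throughout.

\subsection*{Structure of the paper}
In Section \ref{SecSymplectic}, we collect what we need about symplectic singularities. In Section \ref{SecMinimal}, we find the local structure of a minimal model. In Section \ref{SecBlowups}, we construct the weighted blowups and prove Theorems \ref{ThmModel} and \ref{ThmMonodromy}. In Section \ref{SecKulikov}, we prove Theorem \ref{ThmKulikov}.

\section{Symplectic singularities and their deformations}\label{SecSymplectic}

In this section, we recall the structure theory of symplectic singularities and relate their deformations to periods. We often use the following facts, for which see \cite[12.1.4]{KM}. Let $F$ be a fiber of a resolution of a variety with rational singularities. Then $H^1(F,\C)=0$, the group $H^2(F,\Z)$ is the Picard group of a small analytic or formal neighborhood of $F$, and $H_2(F,\Q)$ is spanned by algebraic curves.

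\subsection{Cones and Poisson deformations}
A \emph{symplectic variety} is a normal variety $Y$ with rational singularities and a symplectic form $\sigma$ on its smooth locus. The form induces a Poisson bracket on $\O_Y$. The \emph{strata} of a reduced space $Y$ are the connected components of the successive differences in $Y\supset\Sing Y\supset\Sing\Sing Y\supset\cdots$. For a symplectic variety, they are the symplectic leaves \cite[Theorem 2.3]{Kal}.

A \emph{cone} is an affine symplectic variety $S$ with a torus action that rescales $\sigma$, and a positive real grading of $\C[S]$ induced by the torus. We normalize so that $\sigma$ has degree $1$. A point is allowed as a cone.

\begin{thm}[Namikawa \cite{Nam08,Nam10,Nam11,Nam15}]\label{ThmNamikawa}
Let $S$ be a cone and $\tilde S\to S$ a $\Q$-factorial terminalization. There are a vector space $\fh$, a finite reflection group $W$ acting on it, flat graded Poisson families
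\[
\pi:\cS\to\fc:=\fh/W,\qquad \tilde\cS\to\fh
\]
with central fibers $S$ and $\tilde S$, and a projective morphism $\tilde\cS\to\cS\times_\fc\fh$, such that the following hold.
\begin{enumerate}
\item The family $\pi$ is the universal Poisson deformation of $S$. The torus acts on both families, and linear functions on $\fh$ have the same weight as $\sigma$.
\item The fibers of $\pi$ are symplectic varieties. The morphism $\tilde\cS\to\cS\times_\fc\fh$ is crepant and birational on each fiber, and an isomorphism on a general fiber. The singularities of $\tilde S$ deform locally trivially in $\tilde\cS$.
\item If $\tilde S$ is smooth, then $\fh=H^2(\tilde S,\C)$, the family $\tilde\cS$ is topologically trivial, and the symplectic form on the fiber over $h$ has class $h$.
\item If $\tilde S$ is smooth, then finitely many rational hyperplanes cut the space $\fh_\R=\Cl(\cS\times_\fc\fh)_\R$ into chambers. Each chamber is the relative ample cone of a simultaneous resolution as in (2) and (3).
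\end{enumerate}
\end{thm}

\begin{lem}\label{LemVersal}
Every flat Poisson deformation of the completion $\hat S$ at the vertex, over a complete local $\C$-algebra, is the completion of a pullback of $\pi$.
\end{lem}

\begin{proof}
Present $S$ by homogeneous generators, their relations and their brackets. A first order deformation of $\hat S$ perturbs these data by power series, subject to homogeneous linear conditions. It is therefore a convergent sum of homogeneous first order deformations of $S$. By Theorem \ref{ThmNamikawa}(1), these are trivial outside finitely many degrees, and the homogeneous coordinate changes that trivialize them have a convergent sum. So every first order deformation of $\hat S$ comes from $\pi$. Since $\fc$ is smooth, the lemma follows by induction on the order.
\end{proof}

\begin{lem}\label{LemNontrivial}
If $\tilde S$ is smooth and $c\neq0$, then $\pi^{-1}(c)$ is not isomorphic to $S$ as a variety.
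\end{lem}

\begin{proof}
Otherwise the fiber $\tilde\cS_h$ over a lift $h\neq0$ of $c$ is a projective crepant resolution of $S$. It retracts onto its fiber over the vertex, so its second homology is spanned by algebraic curves. A holomorphic $2$-form vanishes on these. This contradicts Theorem \ref{ThmNamikawa}(3).
\end{proof}

\subsection{The canonical grading}
At a closed point $y$ of a klt variety $Y$, there is a valuation $v$ minimizing the normalized volume, and it is unique up to scaling \cite{XZ21}. The ring $\gr_v\O_{Y,y}$ is finitely generated \cite{XZ25}, and its grading is the minimizer at the vertex of $Y_0=\Spec\gr_v\O_{Y,y}$ \cite{LX}. The normalized volume depends only on the completed local ring, and the minimizer is unchanged by extension of the algebraically closed ground field.

\begin{thm}[Xu--Zhuang \cite{XZ26}; see also \cite{NO}]\label{ThmXZ}
If $Y$ is a symplectic variety, then the initial term of $\sigma$ is nondegenerate on $Y_0$, so that $Y_0$ is a cone. The completions of $Y$ at $y$ and of $Y_0$ at its vertex are isomorphic as Poisson schemes.
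\end{thm}

A \emph{slice} is a cone whose vertex is a stratum and whose grading is the minimizer of the normalized volume. A slice of positive dimension is singular.

\begin{cor}\label{CorSlice}
The completion of a symplectic variety at a closed point is Poisson isomorphic to the completion of $\C^{2j}\times S$ at the origin, for some slice $S$.
\end{cor}

\begin{proof}
By Theorem \ref{ThmXZ} we may start from the vertex of a cone. If the vertex is not a leaf, there are homogeneous functions $p,q$ with $\{p,q\}=1$. Their Hamiltonian vector fields have negative degree, so they are locally nilpotent and split off a factor $\C^2$. Repeat until the vertex is a leaf, and apply Theorem \ref{ThmXZ} to the remaining factor.
\end{proof}

The degrees on a slice could be irrational. Let $\Gamma\subset\R$ be their $\Q$-span. Composing the degrees with a $\Q$-linear map $\Gamma\to\Q$ that fixes $1$ and is close to the inclusion gives a rational grading, which we call a \emph{rational approximation}.

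\begin{lem}\label{LemIntrinsic}
Let $S,S'$ be slices and let $L\supset\C$ be algebraically closed. Every isomorphism $\hat S_L\simeq\hat S'_L$ preserves the filtrations by degree. The same holds for the rational approximations given by one map $\Gamma\to\Q$, if that map is close enough to the inclusion in terms of the degrees of generators of $\C[S]$. For such an approximation, $L[S]$ has no nonzero derivation of negative degree.
\end{lem}

\begin{proof}
Both gradings have log discrepancy $\frac12\dim S$, so the first claim is the uniqueness of the minimizer. Thus a generator of degree $d$ maps to a series of monomials of degree at least $d$. The degrees of monomials form a discrete set. So these inequalities, including the cases of equality, persist under a close approximation.

A derivation preserves the strata, so it vanishes at the vertex. If it had negative degree, it would be locally nilpotent. Its exponential would then be an automorphism that fixes the vertex and does not preserve the filtration.
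\end{proof}

\subsection{Classifying maps and periods}
Let $B$ be a power series ring over $\C$, let $S$ be a slice, and let $A$ be a flat Poisson deformation over $B$ of the completion of $\C^{2j}\times S$. By Lemma \ref{LemVersal}, it is induced from $\C^{2j}\times\cS$ by a map $c:\Spec B\to\fc$. Choose a lift $\tilde c$ to $\fh$, defined over a finite extension $B'$ of $B$ with fraction field $K'$.

\begin{lem}\label{LemPeriods}
Suppose that the generic fiber of $A$ is regular. Then $\tilde S$ is smooth.

Suppose also that the generic fiber maps to $Y\times_U\Spec K'$, where $Y\to U$ is a smooth algebraic family, and that its symplectic form is the pullback of a relatively closed form $\sigma_Y$. Then each coordinate of $\tilde c$ is the value on $[\sigma_Y]$ of a horizontal linear form on $H^2_{\mathrm{dR}}(Y/U)\otimes K'$.
\end{lem}

\begin{proof}
Pull back $\C^{2j}\times\tilde\cS$ to get a projective morphism $\tilde Y\to\Spec(A\otimes_BB')$. It is crepant and birational over the regular generic fiber, so it is an isomorphism there. If $\tilde S$ were singular, it would have a singular point over the vertex. By local triviality, this point would deform to the generic fiber of $\tilde Y$. So $\tilde S$ is smooth.

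Let $F$ be the closed fiber of $\tilde Y$. By the theorem on formal functions, the relative de Rham cohomology of $\tilde Y$, taken with continuous forms, is that of its completion along $F$. In degree two this is $H^2(F,\C)\otimes B'=\fh\otimes B'$ with the trivial connection \cite{Har}. By Theorem \ref{ThmNamikawa}(3), the symplectic form has class $\tilde c$. Pullback on generic fibers now gives a horizontal map $H^2_{\mathrm{dR}}(Y/U)\otimes K'\to\fh\otimes K'$ that sends $[\sigma_Y]$ to $\tilde c$.
\end{proof}

\begin{cor}\label{CorNearby}
Let $S$ be a slice with $\tilde S$ smooth. Let $y^0\in\cS$, let $h^0\in\fh$ lie over $\pi(y^0)$, and let $S'$ be the slice of the fiber of $\pi$ at $y^0$. Then $\tilde S'$ is smooth. The completion of $\cS$ at $y^0$ is induced from $\C^{2j}\times\cS'$ by a formal map $\fc\to\fc'$ that lifts, at $h^0$, to a linear map $\phi:\fh\to\fh'$ with $\phi(h^0)=0$.
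\end{cor}

\begin{proof}
Apply Lemma \ref{LemPeriods} with $Y\to U$ the restriction of $\tilde\cS$ to a general open subset of $\fh$. By Theorem \ref{ThmNamikawa}(3), the values of horizontal linear forms on $[\sigma_Y]$ are the linear functions on $\fh$.
\end{proof}

\section{The local structure of a minimal model}\label{SecMinimal}

In this section, we describe the singularities of a minimal model. From now on, $X\to C^*$ is a projective family of hyperk\"ahler manifolds of dimension $2n$, and $\sigma$, $\eta=\sigma^n$, $\Lambda$ and $\lambda_0$ are as in the introduction.

\subsection{Models}
A \emph{model} of $X$ is a normal Deligne--Mumford stack $\cY$, proper and flat over $C$ and equal to $X$ over $C^*$, such that the components $E_i$ of its special fiber are Cartier. Write $\operatorname{div}(t)=\sum b_iE_i$. Let $a_i$ be the order along $E_i$ of $\eta\wedge dt/t$ as a section of $K_\cY+\sum E_i$, and put $\kappa_i=a_i/b_i$. For a closed point $x$, we write $\hat\O_x$ for the completed local ring of an \'etale chart.

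By \cite{NX}, $X$ extends to a projective $\Q$-factorial variety $\X\to C$ such that $(\X,\X_{0,\mathrm{red}})$ is dlt and $K_\X+\X_{0,\mathrm{red}}\sim_\Q0$. All components $E_i$, $i\in I$, of its special fiber have $\kappa_i=\kappa_{\min}$. Define the model
\[
\cX=\Big[\Spec_\X\bigoplus_{k\in\Z^I}\O_\X\big(\textstyle\sum k_iE_i\big)\Big/\G^I\Big].
\]
Its \'etale charts $V$ are the local covers of $\X$, \'etale in codimension one, on which the $E_i$ become Cartier.

Let $x\in V$ lie on $E_1,\dots,E_r$. Choose equations $z_i$ with $t=z^b:=\prod z_i^{b_i}$. The pair $(V,\sum E_i)$ is dlt, so $V$ is Cohen--Macaulay. The divisor $K_V$ is Cartier, because the divisor of $\eta\wedge dt$ is supported on the $E_i$. By adjunction \cite[Section 4.2]{Kol}, the map $z:V\to\A^r$ is flat near $x$, and its fiber $Z=\{z=0\}$ is normal, klt and Gorenstein. The locus $V^{\mathrm{sm}}$ where $z$ is smooth has complement of codimension at least two, both in $V$ and in $Z$.

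\subsection{The log symplectic form}
Put $\sigma_0=t^{-\lambda_0}\sigma$.

\begin{lem}\label{LemLogSymplectic}
We have $\kappa_{\min}=n\lambda_0$. On $\cX$, the numbers $\lambda_0b_i$ are integers, and $\sigma_0=z^{-\lambda_0b}\sigma$ is a closed nondegenerate relative logarithmic form on $V^{\mathrm{sm}}$.
\end{lem}

\begin{proof}
Make a base change that admits a semistable model. By the definition of $\lambda_0$, the class of $\sigma_0$ is then a section of the canonical extension of $H^2$ that does not vanish at $0$. By \cite{Ste}, $\sigma_0$ is a relative logarithmic form on the semistable model. Logarithmic forms pull back to logarithmic forms, so $\sigma$ has order at least $\lambda_0b_i$ along each component of any model.

By Verbitsky's theorem \cite{Ver}, the cup product embeds $\operatorname{Sym}^nH^2$ in $H^{2n}$. The monodromy is now unipotent, so this extends to an embedding of canonical extensions as a subbundle. Hence $[\sigma_0^n]$ does not vanish at $0$, and $\sigma_0^n$ has order zero along some component. Thus $\kappa_{\min}=n\lambda_0$.

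On $\cX$, the form $\sigma^n$ therefore has order exactly $n\lambda_0b_i$ along each $E_i$. So $\sigma$ has order exactly $\lambda_0b_i$, and $\sigma_0^n$ has no zeros on $V^{\mathrm{sm}}$.
\end{proof}

\subsection{Splitting off the toric factor}
Let $g=\gcd(b_1,\dots,b_r)$, $b'=b/g$ and $\tau=z^{b'}$, so that $t=\tau^g$.

\begin{prop}\label{PropSplitting}
There are a slice $S$ with $\tilde S$ smooth, a formal path $c(\tau)$ in $\fc$ with $c(0)=0$, and variables $\ell$ and $w$, with the following properties. After multiplying the $z_i$ by formal units, $\hat\O_x[[\ell]]$ is the completed local ring at the origin of
\[
\{(z,w,y)\in\A^r\times\A^{2j}\times\cS : \pi(y)=c(z^{b'})\}.
\]
Moreover, if $\gamma$ is a Puiseux series lifting $c$ to $\fh$, then each coordinate of $\gamma$ is a period $\int_\delta\sigma_0$ with $\delta\in H_2(X_t,\C)$.
\end{prop}

\begin{proof}
By normality, the inverse of $\sigma_0$ defines a Poisson bracket on $V$. The function $\tau$ is central, and each ideal $(z_i)$ is Poisson. Let
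\[
\ft=\{v\in\C^r:\textstyle\sum b_iv_i=0\},
\]
and identify $v\in\ft$ with the section $\sum v_iz_i\partial_{z_i}$ of the relative logarithmic tangent bundle along the smooth locus of $Z$. Choose $v$ so that $\langle v,k\rangle=0$, for $k\in\Z^r$, only if $k\in\Z b'$.

\emph{Step 1: $v$ extends to a Poisson derivation.}
In local coordinates on $V^{\mathrm{sm}}$, the form $d\iota_v\sigma_0=\mathcal L_v\sigma_0$ vanishes modulo $(z)=(z_1,\dots,z_r)$. Hence
\[
\iota_v\sigma_0|_Z=\sum_i p_i\,d\log z_i+\theta,
\]
where the $p_i$ are constants and $\theta$ is a closed $1$-form on the smooth locus of $Z$. The form $\theta$ extends to a resolution \cite{GKKP}, and the fiber over $x$ has $H^1=0$. So $\theta=dh$ for some $h\in\hat\O_{Z,x}$. Lift $h$ to $\hat\O_x$, and let $D$ be the Hamiltonian derivation of $\sum p_i\log z_i+h$. It preserves the bracket, and
\[
D\tau=0,\qquad D(\hat\O_x)\subset(z),\qquad Dz_i/z_i\equiv v_i\pmod{(z)}.
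\]

\emph{Step 2: the torus action.}
The graded ring of $\hat\O_x$ for the $(z)$-adic filtration is $\hat\O_{Z,x}[z]$. On $z^k\hat\O_{Z,x}$, the derivation $D$ acts by the scalar $\langle v,k\rangle$. So $\hat\O_x$ is the product of the generalized eigenspaces of $D$, and this decomposition respects the product, the bracket and the ideals $(z_i)$. Let $A$ be the generalized kernel. By the choice of $v$, it is a flat Poisson algebra over $\C[[\tau]]$ with $A/\tau=\hat\O_{Z,x}$.

Replace $z_i$ by its component of eigenvalue $v_i$. This multiplies $z_i$ by a unit congruent to $1$ modulo $(z)$. Then rescale $z_1$ by a unit of $A$ to restore the equation $z^{b'}=\tau$. Comparing graded rings gives
\begin{equation}\label{EqProduct}
\hat\O_x=A[[z]]/(z^{b'}-\tau).
\end{equation}

\emph{Step 3: adjoining logarithms.}
Let $\ell_1,\dots,\ell_r$, with $\sum b_i\ell_i=0$, be the coordinates on $\ft$. For $f\in A$, put
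\[
\{\ell_i,f\}=\{z_i,f\}/z_i,\qquad\{\ell_i,\ell_k\}=\{z_i,z_k\}/z_iz_k.
\]
The right hand sides have eigenvalue zero, so they lie in $A$. These are the brackets of the functions $\log z_i$, so they make $A[[\ell]]$ a flat Poisson algebra over $\C[[\tau]]$.

Let $\mathbb T\subset\G^r$ be the torus with Lie algebra $\ft$. Reading the $d\log z_i$ as invariant forms on $\mathbb T$ turns $\sigma_0|_Z$ into an algebraic symplectic form on the smooth locus of $Z\times\mathbb T$. The Poisson algebra $A[[\ell]]/\tau$ is the completion of this symplectic variety at $(x,1)$. By Corollary \ref{CorSlice} and Lemma \ref{LemVersal}, $A[[\ell]]$ is induced from some $\C^{2j}\times\cS$ by a path $c(\tau)$. Together with \eqref{EqProduct}, this gives the stated description.

\emph{Step 4: periods.}
Substitute $z_i=u^Ne^{\ell_i}$, with $N$ sufficiently divisible. This makes $\tau$ a power of $u$, and maps the generic fiber of $A[[\ell]]\otimes_{\C[[\tau]]}\C[[u]]$ to $X$. The form $\sigma_0$ pulls back to the symplectic form. The generic fiber is regular by \eqref{EqProduct}, so Lemma \ref{LemPeriods} applies. The Gauss--Manin connection has regular singularities, so its formal horizontal linear forms converge and are given by flat classes $\delta$.
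\end{proof}

\section{Weighted blowups and the zeta function}\label{SecBlowups}

In this section, we prove Theorems \ref{ThmModel} and \ref{ThmMonodromy}. We introduce a class of models that contains $\cX$, and show that it is stable under a weighted blowup that improves the singularities.

\subsection{Admissible models}
Let $\cY$ be a model in which each component $E_i$ has been given a \emph{label} $\lambda_i\in\Lambda$. Let $x$ be a closed point that lies on exactly the components $E_1,\dots,E_r$. A \emph{chart} at $x$ is an isomorphism of a power series ring $\hat\O_x[[\ell]]$ with the completed local ring at the origin of
\[
\{(z,w,y)\in\A^r\times\A^k\times\cS:\pi(y)=c(z,w)\}.
\]
Here $S$ is a slice with $\tilde S$ smooth, $z_i$ is an equation of $E_i$, and $c$ is a formal map with $c(0)=0$. We require $c$ to have a lift $\tilde c\in\fh\otimes\C[[z^{1/N},w]]$, for some $N$, such that each linear form $\delta$ on $\fh$ satisfies
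\begin{equation}\label{EqChart}
\delta(\tilde c)=0\quad\text{or}\quad\delta(\tilde c)=\text{unit}\cdot\prod_{i=1}^r z_i^{(\lambda-\lambda_i)b_i}\ \text{ for some }\lambda\in\Lambda.
\end{equation}
Write $\dim S=2m$. The labeled model is \emph{admissible} if each closed point of the special fiber has a chart with $m\le n$ and
\begin{equation}\label{EqBudget}
\kappa_i-m\lambda_i\in\Lambda_{n-m}\qquad(1\le i\le r).
\end{equation}
If \eqref{EqBudget} holds for $m$, it holds for every smaller $m$. In particular, it implies $\kappa_i\in\Lambda_n$. By Lemma \ref{LemLogSymplectic} and Proposition \ref{PropSplitting}, the model $\cX$ is admissible when all labels equal $\lambda_0$.

Consider a chart with $m>0$. Since $X$ is smooth, $\tilde c\neq0$. Let $\lambda^*$ be the smallest $\lambda$ that occurs in \eqref{EqChart}. Then
\begin{equation}\label{EqLeading}
\tilde c=z^e\,\tilde c',\qquad\tilde c'(0)\neq0,\qquad e_i=(\lambda^*-\lambda_i)b_i\ge0.
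\end{equation}
Some $e_i$ is positive, because $c(0)=0$. If $e_i>0$, then $c$ vanishes on $E_i$, so in the chart $E_i$ is the product of $S$ with a smooth space. It follows that if all the $E_i$ are smooth, then $m=0$ in every chart. In that case $\cY$ is smooth and its special fiber has snc support.

\subsection{The center}
Let $\cY$ be admissible, with some singular component. Among the singular components choose one, $E_i$, with the smallest label. Let $\Sigma$ be a connected component of the last nonempty term of $\Sing E_i\supset\Sing\Sing E_i\supset\cdots$. It is smooth and closed.

Take a chart at a point of $\Sigma$. It has $m>0$, so $e_j>0$ for some $j$, and this $E_j$ is singular. Hence $\lambda_i\le\lambda_j<\lambda^*$, and $e_i>0$. So $E_i$ is locally a product with $S$, and
\[
\Sigma=\{y=0,\ z_i=0\},\qquad 2m=\operatorname{codim}(\Sigma,E_i).
\]
We want to blow up $\Sigma$, giving the coordinates $y$ their degrees and $z_i$ the degree $1/e_i$. The following lemma will show that these local recipes agree.

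Let $R$ be a complete local ring with algebraically closed residue field $L\supset\C$, and let $z\in R$ be a nonzerodivisor. Suppose that $R/z\simeq\hat S_L$, and filter it by a rational approximation as in Lemma \ref{LemIntrinsic}. Call a complete multiplicative filtration of $R$ \emph{balanced of weight $a>0$} if:
\begin{itemize}
\item it induces the given filtration on $R/z$;
\item $z$ has degree $a$, and $\gr R$ is a flat deformation of $L[S]$ over $L[z]$;
\item this deformation is not trivial.
\end{itemize}

\begin{lem}\label{LemUnique}
The ring $R$ has at most one balanced filtration.
\end{lem}

\begin{proof}
Let $F$ and $F'$ be balanced, of weights $a$ and $a'$. Lift homogeneous generators of $L[S]\subset R/z$ to elements $y_k$ of the same degree for $F$, and to elements $y'_k$ of the same degree for $F'$. Fix monomials $M_\beta$ in the generators that form a basis of $L[S]$. The elements $z^qM_\beta(y)$ form a topological basis of $R$ over a coefficient field.

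For $u\ge a$, let $F_u$ be the filtration in which $z^qM_\beta(y)$ has degree $qu+\deg M_\beta$. It is multiplicative, $F_a=F$, and $\gr_{F_u}R=L[S][z]$ for $u>a$. Define $F'_u$ in the same way.

Since $y'_k\equiv y_k$ modulo $z$, there is a smallest $u\ge\max(a,a')$ such that each $y'_k$ has $F_u$-degree at least $\deg y_k$. For this $u$ we have $F'_u\subset F_u$. The induced map of graded rings is the identity modulo $z$. By flatness it is an isomorphism, so $F_u'=F_u$.

If $u>\max(a,a')$, this map is a graded automorphism of $L[S][z]$ over $L[z]$. It is not the identity, by the minimality of $u$. Its first nonzero term of positive order in $z$ is then a derivation of $L[S]$ of negative degree, contradicting Lemma \ref{LemIntrinsic}. So $u=\max(a,a')$. If $a\neq a'$, then exactly one of $\gr_{F_u}R$ and $\gr_{F'_u}R$ is a trivial deformation, which is impossible. Hence $a=a'$ and $F=F'$.
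\end{proof}

\begin{prop}\label{PropCenter}
The number $\lambda^*$ is the same for all charts at points of $\Sigma$. One can choose rational approximations of the gradings, and a filtration $(\I_q)$ of $\O_\cY$ by coherent ideals cosupported on $\Sigma$, with the following property. In every such chart, $\I_q$ is generated by the monomials in $y$ and $z_i$ of degree at least $q$, where $\deg z_i=1/e_i$.
\end{prop}

\begin{proof}
Work in an \'etale chart $V$ of $\cY$ in which $\Sigma$ is irreducible, with generic point $\zeta$. Let $O=\hat\O_x[[\ell]]$ be a chart at $x\in\Sigma$, and let $\fp=(y,z_i)$. The map $\O_{V,x}\to O$ is faithfully flat, and the ideal of $\Sigma$ generates $\fp$. Localize $O$ at $\fp$, complete, and enlarge the residue field. This gives a ring
\[
R=\hat\O_{V,\zeta}\,\hat\otimes_{\C(\zeta)}L
\]
with $L$ algebraically closed. For any two charts, we may take the same $L$.

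We have $R/z_i\simeq\hat S_L$. By Lemma \ref{LemIntrinsic}, the filtration on this ring does not depend on the chart. We can therefore fix one map $\Gamma\to\Q$ for all of $\Sigma$, and the resulting rational filtration of $R/z_i$ is also independent of the chart.

The ring $\C[\cS]$ is a graded free module over $\C[\fc]$. By \eqref{EqLeading}, the monomial filtration of $O$ thus has the graded ring of
\[
\{(y,z_i)\in\cS\times\A^1:\pi(y)=[z^e\,\tilde c'|_{z_i=0}]\}
\]
over $O/\fp$, where brackets denote the image in $\fc$. Its graded pieces are free over $O/\fp$, so the ideals of the filtration are $\fp$-primary. Over $L$, the fiber at $z_i=1$ is a fiber of $\pi$ over a nonzero point. By Lemma \ref{LemNontrivial} and the Lefschetz principle, the induced filtration of $R$ is balanced of weight $1/e_i$.

By Lemma \ref{LemUnique}, this filtration and the number $e_i$ do not depend on the chart, and the filtration is invariant under $\operatorname{Aut}(L/\C(\zeta))$. Its ideals have finite colength, so they descend to $\O_{V,\zeta}$. Let $\I_q\subset\O_V$ be the corresponding ideals primary to $\Sigma$. By flatness $\I_qO$ is $\fp$-primary. It agrees with the monomial ideal at $\fp$, so the two are equal. The $\I_q$ are compatible with \'etale localization, so they descend to $\cY$.
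\end{proof}

\subsection{The blowup}
Choose $N$ so that $N/e_i$ and all the numbers $N\deg y_k$ are integers. Let $\epsilon$ be a variable, and let
\[
\cB=\Spec_\cY\bigoplus_{q\in\Z}\I_{q/N}\,\epsilon^{-q},
\]
where $\I_q=\O_\cY$ for $q\le0$. Let $\cB_+\subset\cB$ be the open substack on which the summands with $q>0$ do not all vanish. The weighted blowup is $\cY'=[\cB_+/\G]$. It is a model, it is isomorphic to $\cY$ outside $\Sigma$, and its exceptional divisor is $E^*=\{\epsilon=0\}$. Give $E^*$ the label $\lambda^*$, and keep the labels of the other components.

\begin{prop}\label{PropBlowup}
The model $\cY'$ is admissible, and the ratio of $E^*$ is
\begin{equation}\label{EqNewRatio}
\kappa^*=\kappa_i+m(\lambda^*-\lambda_i).
\end{equation}
\end{prop}

\begin{proof}
In a chart, $\cB$ is obtained by the substitutions
\[
y_k\mapsto\epsilon^{N\deg y_k}y_k,\qquad z_i\mapsto\epsilon^{N/e_i}z_i.
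\]
It is given by $\pi(y)=[\tilde c_{\mathrm{new}}]$, where $\tilde c_{\mathrm{new}}$ is $\epsilon^{-N}$ times the transform of $\tilde c$. The open set $\cB_+$ is $\{(y,z_i)\neq0\}$.

The log canonical sheaf of the chart is generated by $\sigma_\cS^m\wedge\bigwedge d\log z_j\wedge dw$, where $\sigma_\cS$ is the relative symplectic form of $\cS$. This generator has degree $m$, so $E^*$ has log discrepancy $Nm$. Therefore
\[
b^*=\frac N{e_i}\,b_i,\qquad a^*=\frac N{e_i}\,a_i+Nm.
\]
Since $e_i=(\lambda^*-\lambda_i)b_i$, this gives \eqref{EqNewRatio}, and also $N=(\lambda^*-\lambda_i)b^*$.

Let $\delta(\tilde c)\neq0$ have exponent $\lambda$ in \eqref{EqChart}. Then $\delta(\tilde c_{\mathrm{new}})$ is a unit times the same monomial in $z$, times $\epsilon$ to the power
\[
(\lambda-\lambda_i)b^*-N=(\lambda-\lambda^*)b^*.
\]
So $\tilde c_{\mathrm{new}}$ satisfies \eqref{EqChart} for the new labels.

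Now take a closed point of $\cY'$ over $x$, and lift it to a point $(y^0,z_i^0)$ of $\cB_+$ with $\epsilon=0$. The map $\cB_+\to\cY'$ is smooth, so it is enough to find a chart at the lift. Let $h^0$ be the value of $\tilde c_{\mathrm{new}}$ there, and apply Corollary \ref{CorNearby}. The completion of $\cB_+$ is then a smooth space times
\[
\{\pi'(y')=[\phi(\tilde c_{\mathrm{new}})]\}.
\]
If $z_i^0\neq0$, we count $z_i-z_i^0$ among the variables $w$. Since $\phi$ is linear and $\phi(h^0)=0$, this is a chart.

Finally, $\dim S'\le2m$. So \eqref{EqBudget} persists for the old components. It holds for $E^*$ because $\kappa^*-m\lambda^*=\kappa_i-m\lambda_i$.
\end{proof}

\begin{eg}
Consider a family of K3 surfaces that acquires a node $y_1y_2+y_3^2=t$, with $\sigma$ normalized so that $\lambda_0=0$. Here $W=\{\pm1\}$, and $\tilde c=t^{1/2}$ is the period of the vanishing cycle up to a constant. The blowup above has $m=1$ and $\kappa^*=\lambda^*=1/2$. This accounts for the two poles $0$ and $-1/2$ in \cite[Example 5.3.5]{HN18}.
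\end{eg}

\subsection{Proofs of Theorems \ref{ThmModel} and \ref{ThmMonodromy}}

\begin{proof}[Proof of Theorem \ref{ThmModel}]
Start from $\cX$, and repeat the blowup as long as some component is singular. We first show that this stops.

Let $\lambda$ be the smallest label of a singular component. The new divisor has label $\lambda^*>\lambda$. If $E_j$ meets $\Sigma$ and $\lambda_j\le\lambda$, then $e_j>0$, so $E_j$ is singular and $\lambda_j=\lambda$. Thus smooth components of label at most $\lambda$ are untouched.

For a component $E_j$ of label $\lambda$ that meets $\Sigma$, the map $\tilde c_{\mathrm{new}}$ vanishes on $\{z_j=0\}$. So in $\cB_+$, the strict transform of $E_j$ is open in the product of $S$ with a smooth space on which $\epsilon$ is a coordinate. None of its strata lies in $E^*$. Its strata therefore correspond to the strata of $E_j$ that are not contained in $\Sigma$. Hence the total number of singular strata on components of label $\lambda$ drops. After finitely many steps $\lambda$ increases, and $\Lambda$ is finite.

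We end with an admissible model $\cY$ whose components are all smooth. As noted above, $\cY$ is then smooth, its special fiber has snc support, and $\kappa_i\in\Lambda_n$ for all $i$.

It remains to pass to the zeta function. By construction $\cY=[Q/G]$, where $Q$ is a smooth variety, $G$ is a torus acting with finite stabilizers, and $Q$ is affine over the coarse space $Y$. Fix a closed point of $Y_0$. The orbit over it is smooth and closed. Over a Zariski neighborhood $U$ of the point, this orbit is cut out by semi-invariant functions with independent differentials. We may choose these functions to include equations of the $E_i$ through the point. After shrinking $U$, they define an snc divisor on $Q$. Its image makes $U$ toroidal, with $t$ a unit times a monomial.

So $U$ is log smooth over $(C,0)$, for a log structure that may have horizontal components. The formula of Bultot and Nicaise \cite[Section 5]{BN} applies to such models. It shows that the contribution of $U$ to $Z_{X,\eta}$ is rational, with denominators $1-\LL^{-a}T^b$ in which $a/b$ is the ratio of a component of $U_0$. These ratios are among the $\kappa_i$. The zeta function is additive over Zariski open covers of $Y_0$, so the same holds for $Z_{X,\eta}$.
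\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMonodromy}]
We first reduce to a family over a curve, by the approximation argument of \cite[Section 4.2]{NX}. A projective snc model of $X$ over $\C[[t]]$, together with $\eta$, agrees modulo any given power of $t$ with a model defined over an algebraic curve. The two generic fibers lie in one connected smooth family, so the new fibers are hyperk\"ahler. The zeta function and the monodromy eigenvalues depend only on a sufficiently high truncation.

Multiplying $\eta$ by a unit times a power of $t$ shifts all the $\kappa_i$ by the same integer. So we may take $\eta=\sigma^n$, and Theorem \ref{ThmModel} applies.

For $\lambda\in\Lambda$, the power $t^\lambda$ occurs in a period, so $e^{\pm2\pi i\lambda}$ are eigenvalues of the monodromy on $H^2$. For $\kappa\in\Lambda_n$, the number $e^{-2\pi i\kappa}$ is therefore an eigenvalue on $\operatorname{Sym}^nH^2$. This space embeds equivariantly in $H^{2n}$ by \cite{Ver}.
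\end{proof}

\section{Kulikov models}\label{SecKulikov}

In this section, we prove Theorem \ref{ThmKulikov}. We construct simultaneous resolutions locally, and use one real cohomology class to make compatible choices.

\subsection{Local simultaneous resolutions}
Choose $N$ divisible by the multiplicities $b_i$ of $\cX$ and by the orders of the monodromy eigenvalues on $H^2$. Take the root stack of $\cX$ of order $N/b_i$ along each $E_i$, make the base change $t=s^N$, and normalize. We get a stack $\cX'$ with analytic charts $V$ on which $s=z_1\cdots z_r$. The map $z:V\to\C^r$ is flat and its fibers have rational singularities, so $V$ has rational singularities. Proposition \ref{PropSplitting} still describes the completion at a point $x$. The lift $\gamma$ now lies in $\fh\otimes\C[[s]]$, because its coordinates are periods.

A \emph{resolution at $x$} is a projective morphism $\tilde V\to V$ over the germ at $x$ such that $\tilde V\to\C^r$ is smooth, and which is birational on each fiber of $z$ and an isomorphism where $s\neq0$. Such a morphism is small.

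\begin{lem}\label{LemLocalRes}
Each chamber of Theorem \ref{ThmNamikawa}(4) gives a resolution at $x$ on which the classes in that chamber are relatively ample. Its fiber $F$ over $x$ has $H^2(F,\R)=\fh_\R$, and the period of $\sigma_0$ over the cycle obtained by transporting $\delta\in H_2(F,\Q)$ is $\delta(\gamma)$.
\end{lem}

\begin{proof}
Pull back the simultaneous resolution along $\gamma$. This gives a small projective modification of $\Spec\hat\O_x[[\ell]]$, which is the Proj of the divisorial algebra of a Weil divisor class. The germ $V$, its completion and $\hat\O_x[[\ell]]$ have the same class group. Indeed, in each case it is $H^2$ of the fiber of a resolution, modulo exceptional divisors. So the modification is pulled back from $V$, and its properties descend by faithful flatness. The assertion on periods follows from Theorem \ref{ThmNamikawa}(3), as in the proof of Lemma \ref{LemPeriods}.
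\end{proof}

\begin{lem}\label{LemWalls}
If $\delta\in H_2(F,\Q)$ defines one of the hyperplanes of Theorem \ref{ThmNamikawa}(4), then $\delta(\gamma)\neq0$.
\end{lem}

\begin{proof}
The hyperplane contains a facet of some chamber. This facet defines a contraction of the corresponding resolution $\tilde S$. Let $F_1$ be a positive-dimensional fiber of the contraction over the vertex of $S$. The space $H_2(F_1,\Q)$ is spanned by curves, and their classes in $H_2(F,\Q)$ are multiples of $\delta$.

Suppose that $\delta(\gamma)=0$. Then the symplectic deformation of the formal neighborhood of $F_1$ along $\gamma$ has period zero. The structure sheaf of this neighborhood has no higher cohomology, so its symplectic deformations are classified by their periods \cite{KV}. The deformation is therefore trivial, and $F_1$ deforms to the fibers with $s\neq0$. This is impossible, since the resolution is an isomorphism there.
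\end{proof}

\subsection{Gluing}
Identify the groups $H^2(X_s,\R)$ for small real $s>0$. Choose a class $\alpha$ in this space that is nonzero on every nonzero class of $H_2(X_s,\Q)$.

Let $\tilde V$ be a resolution at $x$. For suitable representatives of the germs, $\tilde V$ retracts onto $F$ and onto each nearby fiber of $z$. So for small $z\in(\C^*)^r$ we have
\begin{equation}\label{EqClassGroup}
\Cl(V,x)_\R=H^2(F,\R)=H^2(V_z,\R).
\end{equation}
The composite sends a divisor to its Chern class on the Milnor fiber $V_z$, so it does not depend on $\tilde V$. For $z$ in the connected set $\{z_1\cdots z_r>0\}$, the fiber $V_z$ maps to $X_s$ with $s>0$. Thus $\alpha$ defines a class $\alpha_x\in\Cl(V,x)_\R$. Multiplying the $z_i$ by units changes this map by a homotopy, so $\alpha_x$ is intrinsic. We call $\tilde V$ \emph{positive} if $\alpha_x$ is relatively ample on it.

\begin{proof}[Proof of Theorem \ref{ThmKulikov}]
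A positive resolution exists at each point. Indeed, by Lemmas \ref{LemLocalRes} and \ref{LemWalls}, a class $\delta$ defining one of the hyperplanes has a nonzero period. So its image in $H_2(X_s,\Q)$ is nonzero, and $\alpha_x(\delta)\neq0$. Hence $\alpha_x$ lies in a chamber, and Lemma \ref{LemLocalRes} applies.

The positive resolution is unique, since two small modifications with a common relatively ample class are isomorphic. It is also positive at the points $x'$ near $x$. To see this, note that a Milnor fiber at $x'$ is homotopic to an open subset of some $V_z$. By \eqref{EqClassGroup}, $\alpha_{x'}$ is then the restriction of $\alpha_x$.

The positive resolutions are therefore compatible with changes of chart. They glue to a proper morphism $\tilde\cX\to\cX'$ that is an isomorphism over the punctured disk. Each chart $\tilde V$ is smooth over $\C^r$, which proves (1).

The morphism $\tilde\cX\to\cX'$ is small. By Lemma \ref{LemLogSymplectic}, $\sigma_0$ is thus a nondegenerate relative logarithmic form outside a subset of codimension two. It extends over that subset by Hartogs' theorem. The extension is nondegenerate, because the zero locus of $\sigma_0^n$ is either empty or a divisor. This proves (2).
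\end{proof}

\begin{thebibliography}{GKKP11}

\bibitem[ATW24]{ATW} D.~Abramovich, M.~Temkin and J.~W{\l}odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory 18 (2024).

\bibitem[BJ17]{BJ} S.~Boucksom and M.~Jonsson, \emph{Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. 4 (2017).

\bibitem[BN20]{BN} E.~Bultot and J.~Nicaise, \emph{Computing motivic zeta functions on log smooth models}, Math. Z. 295 (2020).

\bibitem[GHH19]{GHH} M.~Gulbrandsen, L.~H.~Halle and K.~Hulek, \emph{A GIT construction of degenerations of Hilbert schemes of points}, Doc. Math. 24 (2019).

\bibitem[GKKP11]{GKKP} D.~Greb, S.~Kebekus, S.~Kov\'acs and T.~Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).

\bibitem[Har75]{Har} R.~Hartshorne, \emph{On the De Rham cohomology of algebraic varieties}, Publ. Math. IH\'ES 45 (1975).

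\bibitem[HN11]{HN11} L.~H.~Halle and J.~Nicaise, \emph{Motivic zeta functions of abelian varieties, and the monodromy conjecture}, Adv. Math. 227 (2011).

\bibitem[HN18]{HN18} L.~H.~Halle and J.~Nicaise, \emph{Motivic zeta functions of degenerating Calabi-Yau varieties}, Math. Ann. 370 (2018).

\bibitem[Jas17]{Jas} A.~Jaspers, \emph{The monodromy property for K3 surfaces allowing a triple-point-free model}, arXiv:1706.07086.

\bibitem[JN20]{JN} M.~Jonsson and J.~Nicaise, \emph{Convergence of $p$-adic pluricanonical measures to Lebesgue measures on skeleta in Berkovich spaces}, J. \'Ec. polytech. Math. 7 (2020).

\bibitem[Kal06]{Kal} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).

\bibitem[KLSV18]{KLSV} J.~Koll\'ar, R.~Laza, G.~Sacc\`a and C.~Voisin, \emph{Remarks on degenerations of hyper-K\"ahler manifolds}, Ann. Inst. Fourier 68 (2018).

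\bibitem[KM92]{KM} J.~Koll\'ar and S.~Mori, \emph{Classification of three-dimensional flips}, J. Amer. Math. Soc. 5 (1992).

\bibitem[Kol13]{Kol} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem[Kul77]{Kul} V.~Kulikov, \emph{Degenerations of K3 surfaces and Enriques surfaces}, Math. USSR Izv. 11 (1977).

\bibitem[KV02]{KV} D.~Kaledin and M.~Verbitsky, \emph{Period map for non-compact holomorphically symplectic manifolds}, Geom. Funct. Anal. 12 (2002).

\bibitem[LX18]{LX} C.~Li and C.~Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. 1 (2018).

\bibitem[Nag08]{Nag} Y.~Nagai, \emph{On monodromies of a degeneration of irreducible symplectic K\"ahler manifolds}, Math. Z. 258 (2008).

\bibitem[Nam08]{Nam08} Y.~Namikawa, \emph{Flops and Poisson deformations of symplectic varieties}, Publ. Res. Inst. Math. Sci. 44 (2008).

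\bibitem[Nam10]{Nam10} Y.~Namikawa, \emph{Poisson deformations of affine symplectic varieties, II}, Kyoto J. Math. 50 (2010).

\bibitem[Nam11]{Nam11} Y.~Namikawa, \emph{Poisson deformations of affine symplectic varieties}, Duke Math. J. 156 (2011).

\bibitem[Nam15]{Nam15} Y.~Namikawa, \emph{Poisson deformations and birational geometry}, J. Math. Sci. Univ. Tokyo 22 (2015).

\bibitem[NO25]{NO} Y.~Namikawa and Y.~Odaka, \emph{Canonical torus action on symplectic singularities}, preprint, 2025.

\bibitem[NX16]{NX} J.~Nicaise and C.~Xu, \emph{The essential skeleton of a degeneration of algebraic varieties}, Amer. J. Math. 138 (2016).

\bibitem[Ove21]{Ove} O.~Overkamp, \emph{Degeneration of Kummer surfaces}, Math. Proc. Cambridge Philos. Soc. 171 (2021).

\bibitem[Pag20]{Pag} L.~Pagano, \emph{Motivic zeta function of the Hilbert schemes of points on a surface}, arXiv:2012.07026.

\bibitem[PP81]{PP} U.~Persson and H.~Pinkham, \emph{Degeneration of surfaces with trivial canonical bundle}, Ann. of Math. 113 (1981).

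\bibitem[Shi19]{Shi} S.~Shivaprasad, \emph{Convergence of volume forms on a family of log-Calabi-Yau varieties to a non-Archimedean measure}, arXiv preprint, 2019.

\bibitem[Ste76]{Ste} J.~Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).

\bibitem[Ver96]{Ver} M.~Verbitsky, \emph{Cohomology of compact hyperk\"ahler manifolds and its applications}, Geom. Funct. Anal. 6 (1996).

\bibitem[XZ21]{XZ21} C.~Xu and Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).

\bibitem[XZ25]{XZ25} C.~Xu and Z.~Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. 38 (2025).

\bibitem[XZ26]{XZ26} C.~Xu and Z.~Zhuang, \emph{Stable degeneration, non-degenerate forms, and Kaledin's conjecture}, preprint, 2026.

\end{thebibliography}

\end{document}
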